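\documentclass[reqno,10pt]{amsart}
\numberwithin{equation}{section}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}
\newtheorem{normalization}{Normalization}

\begin{document}

\title[Monotonicity formulas on groups of Iwasawa type]{Monotonicity formulas and the Yamabe equation\\ on groups of Iwasawa type}
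\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $-\Delta u=u^p$ on the complex, quaternionic and octonionic Heisenberg groups. To each positive solution we attach a flux which is nonnegative, is monotone along level sets, and vanishes only on the standard bubbles. We then prove a universal decay estimate for this flux. It follows that every positive entire solution of the Yamabe equation on these groups is a bubble, with no hypothesis on its energy, size or decay, and that no positive entire solution exists for a subcritical exponent $p>1$. In particular, the conjecture of Garofalo and Vassilev holds on every group of Iwasawa type, including the octonionic one.
\end{abstract}

\maketitle

\noindent\textsc{MSC (2020): 35B53, 35B33, 35R03, 53C17.}

\section{Introduction}

Fix integers $m\geq 2$, $k\geq 1$ and skew-symmetric endomorphisms $J_1,\dots,J_k$ of $\R^m$ such that
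\begin{equation}\label{eq:cliff}
J_\al J_\beta+J_\beta J_\al\,=\,-2\,\delta_{\al\beta}\,I\,.
\end{equation}
Greek indices run from $1$ to $k$. We also set $J_0=I$, and capital indices run from $0$ to $k$.

\subsection{Groups of Iwasawa type.}
For $a,a'\in\R^m$, let $[a,a']\in\R^k$ have components $\ip{J_\al a}{a'}$. The \emph{group of Heisenberg type}~\cite{Kap} defined by~\eqref{eq:cliff} is $\G=\R^m\times\R^k$ with the product
\[
(a,b)\cdot(a',b')\,=\,\big(a+a',\,b+b'+\tfrac12[a,a']\big)\,.
\]
It carries the left invariant vector fields $T_\al=\pa_{b_\al}$ and $X_i=\pa_{a_i}+\frac12\sum_\al (J_\al a)_i\,T_\al$. The $T_\al$ are central, and
\begin{equation}\label{eq:comm}
[X_i,X_j]\,=\,\sum_\al\ip{J_\al \mathsf e_i}{\mathsf e_j}\,T_\al\,,
\end{equation}
where $(\mathsf e_i)$ is the standard basis of $\R^m$. For a function $f$, a vector $v\in\R^m$ and an $\R^m$-valued function $Y$ we write
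\[
\na f=(X_1f,\dots,X_mf)\,,\qquad \na_v=\sum_i v_iX_i\,,\qquad \dv Y=\sum_iX_iY_i\,,\qquad \Delta=\dv\na\,.
\]
Volume integrals refer to the Lebesgue measure, for which the $X_i$ are divergence free. The dilations are $\delta_s(a,b)=(sa,s^2b)$, and the homogeneous dimension is $Q=m+2k\geq4$. The gauge of $q=(a,b)$ is $|q|=(|a|^4+16|b|^2)^{1/4}$, and $B_R=\{|q|<R\}$.

The following hypothesis is in force in the whole paper.

\begin{assumption}\label{ass:J2}
For every $v\in\R^m$, the span $V_v$ of $v,J_1v,\dots,J_kv$ is invariant under $J_1,\dots,J_k$.
\end{assumption}

This is the $J^2$-condition of Cowling, Dooley, Kor\'anyi and Ricci~\cite{CDKR}. It singles out the groups \emph{of Iwasawa type}, that is, the nonabelian nilpotent factors in the Iwasawa decompositions of the simple Lie groups of real rank one. They are the Heisenberg groups ($k=1$, $m=2n$), the quaternionic Heisenberg groups ($k=3$, $m=4n$) and the octonionic Heisenberg group ($k=7$, $m=8$).

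\subsection{Setting of the problem and statement of the main results.}
We study the equation
\begin{equation}\label{eq:pb}
-\Delta u\,=\,\frac{m(Q-2)}{4}\,u^p\,,\qquad 1<p\leq p^*:=\frac{Q+2}{Q-2}\,.
\end{equation}
The constant in front of $u^p$ can be changed at will by rescaling $u$. By a \emph{solution} we mean a smooth positive solution. This is no restriction. A nonnegative, locally bounded weak solution on a connected open set is either zero, or positive and smooth, by the subelliptic estimates of~\cite{Fol} and the strong maximum principle of~\cite{Bon}.

For $p=p^*$, \eqref{eq:pb} is the Yamabe equation of $\G$. Its model solutions are the functions
\begin{equation}\label{eq:bubble}
u_\ep(a,b)\,=\,\bigg(\frac{\ep^2}{(\ep^2+|a|^2/4)^2+|b|^2}\bigg)^{\!\frac{Q-2}{4}},\qquad \ep>0\,,
\end{equation}
and their left translates $q\mapsto u_\ep(q_0^{-1}q)$. We call these \emph{bubbles}, with \emph{center} $q_0$. Garofalo and Vassilev~\cite{GV2} conjectured that on a group of Heisenberg type they are the only solutions of finite energy. For groups of Iwasawa type we prove this, and we remove the energy hypothesis.

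\begin{theorem}[Classification Theorem]\label{thm:class}
Let $\G$ be a group of Iwasawa type.
\begin{itemize}
\item[(i)] If $p=p^*$, every solution of~\eqref{eq:pb} on $\G$ is a bubble.
\item[(ii)] If $1<p<p^*$, equation~\eqref{eq:pb} has no solution on $\G$.
\end{itemize}
\end{theorem}

In Euclidean space these statements are the theorems of Caffarelli--Gidas--Spruck~\cite{CGS} and of Gidas--Spruck~\cite{GS}. The proof of the first relies on reflections, which have no adequate counterpart on $\G$.

\begin{remark}\label{rem:history}
The earlier results known to us are the following.
\begin{itemize}
\item For $k=1$, Jerison and Lee~\cite{JL} proved {\rm(i)} for solutions of finite energy, and Ma and Ou~\cite{MO} proved {\rm(ii)}. The energy hypothesis was removed for $m=2$ in~\cite{CLMR} and for $m=4$ in~\cite{FV}. These two papers treat larger $m$ under additional decay or integrability conditions. We believe that an unconditional proof for all Heisenberg groups has been announced recently, and for $k=1$ we claim only a short proof.
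\item For $k=3$, Ivanov, Minchev and Vassilev~\cite{IMV1,IMV2} proved {\rm(i)} for solutions of finite energy.
\item For $k=7$, the finite energy solutions were classified under a partial symmetry hypothesis in~\cite{GV2}, and the minimizers of the Sobolev quotient in~\cite{CLZ}. Minimizers are known on all groups of Heisenberg type~\cite{Yang}.
\item On every stratified group, {\rm(ii)} holds for $p\leq Q/(Q-2)$, see~\cite{CDC}.
\end{itemize}
To the best of our knowledge, both parts of Theorem~\ref{thm:class} are new for $k=3$ and $k=7$. For $k=7$, part {\rm(i)} is new even among solutions of finite energy.
\end{remark}

Theorem~\ref{thm:class} comes from a local statement, which we now prepare. Given a solution $u$, set
\begin{equation}\label{eq:h}
h=u^{-\frac{4}{Q-2}}\,,\qquad \sigma=\frac{Q+2-p(Q-2)}{4}\in[0,1)\,,
\end{equation}
so that $\sigma=0$ exactly when $p=p^*$. From the gradient of $h$ and its vertical derivatives we build
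\begin{equation}\label{eq:first}
\begin{gathered}
\xi=\na h\,,\qquad t_\al=\tfrac12T_\al h\,,\qquad J=\sum_\al t_\al J_\al\,,\qquad \tau=\sum_\al t_\al^2\,,\\
\mu=\frac{|\xi|^2}{4h}\,,\qquad \la=\mu+h^\sigma\,,\qquad \rho=\la^2+\tau\,,\qquad P=\frac{\rho}{h}\,,\qquad y=\frac{\la\xi-J\xi}{h}\,.
\end{gathered}
\end{equation}
Let $H_{ij}=\frac12(X_iX_j+X_jX_i)h$, and define
\begin{equation}\label{eq:second}
\Pi=\frac1{2h}\sum_AJ_A\xi\otimes J_A\xi\,,\qquad S=H-\la I-\Pi\,,\qquad G_\al=\na t_\al-\tfrac12J_\al y\,.
\end{equation}
On a bubble, $P$ is constant and $S$ and the $G_\al$ vanish (see Remark~\ref{rem:model}). Finally, let
\begin{equation}\label{eq:Z}
e=\frac{S\xi}{2h}\,,\qquad s_\al=\frac{SJ_\al\xi}{2h}\,,\qquad s_t=\sum_\al t_\al s_\al\,,\qquad G_t=\sum_\al t_\al G_\al\,,\qquad Z=\la e-2s_t+3G_t\,.
\end{equation}
We call $\Omega$ \emph{admissible} if it is a nonempty bounded open set with smooth boundary and $u$ is defined near $\overline\Omega$. For such a set we consider the flux
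\begin{equation}\label{eq:U}
U(\Omega)\,=\int_{\pa\Omega}h^{-Q/2}\,\sum_i Z_i\,(X_i\cdot{\rm n})\,{\rm d}\mathscr H^{m+k-1}\,,
\end{equation}
where the outer unit normal ${\rm n}$, the product $X_i\cdot{\rm n}$ and the surface measure are the Euclidean ones.

\begin{theorem}[Monotonicity-Rigidity Theorem]\label{thm:main}
Let $u$ be a solution of~\eqref{eq:pb} on an open subset of a group of Iwasawa type.
\begin{itemize}
\item[(i)] If $\Omega\subseteq\Omega'$ are admissible, then $0\leq U(\Omega)\leq U(\Omega')$. In particular $R\mapsto U(B_R)$ is nondecreasing and $c\mapsto U(\{u>c\})$ is nonincreasing, as long as these sets are admissible.
\item[(ii)] For a connected admissible set $\Omega$, we have $U(\Omega)=0$ if and only if $p=p^*$ and $u$ agrees with a bubble on $\Omega$.
\item[(iii)] There is a constant $C=C(m,k,p)$ such that, whenever $B_{2R}$ is admissible,
\begin{equation}\label{eq:decay}
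U(B_R)\,\leq\,C\,R^{-\beta}\,,\qquad \beta=2+\frac{(Q-4)\,\sigma}{1-\sigma}\,\geq\,2\,.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Assumption~\ref{ass:J2} enters only through Lemma~\ref{le:alg}, but it is essential there. We do not settle the conjecture of~\cite{GV2} for the groups of Heisenberg type which are not of Iwasawa type.
\end{remark}

\subsection{Strategy of the proof.}
Our argument resembles the scheme that Borghini and Mazzieri~\cite{BM} applied to static metrics, building on~\cite{AM}. It has three steps. One changes the unknown so that a first order quantity is constant on the model solution. One writes the Bochner formula as a weighted divergence identity with nonnegative right hand side. Integrating over the region bounded by a level set, one gets a monotone boundary integral, which vanishes only if a Hessian does. Here the first order quantity is $P$, and the identity is
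\[
\dv\big(h^{-Q/2}Z\big)\,=\,h^{-Q/2}\,\cD\,,\qquad \cD\,\geq\,\frac1{10}\Big(\frac{\la}{h}\,|S|^2+\sum_\al|G_\al|^2\Big)\,.
\]
Identities of this kind go back to Obata~\cite{Oba}. For $k=1$ ours is a form of the identity of Jerison and Lee~\cite{JL} and of its subcritical extension in~\cite{MO}. The vector field~\eqref{eq:Z} has the same three coefficients on all groups of Iwasawa type.

In~\cite{BM}, the flux at the far end is controlled by compactness and by a gradient estimate coming from the maximum principle. We have neither. Moreover, an ordinary cutoff function $\eta_0$ gives a poor estimate: each concentrated bubble lying where $\na\eta_0\neq0$ produces an error of fixed size, and the number of such bubbles is unknown.

To avoid this, we attach to each point $q$ the center $c(q)$ of the bubble that osculates $u$ at $q$, and we replace $\eta_0(q)$ by $\eta_0(c(q))$. In other words, we measure the flux through the level sets of $|c|$ instead of the gauge spheres. On an exact bubble $c$ is constant, and in general $\na c$ is controlled by $\sqrt{\cD}$. Where $u$ is concentrated, the error is therefore a small multiple of $\cD$ and can be absorbed. In the remaining region $u$ and $\na\log u$ are bounded, and only the vertical derivatives have to be estimated. We do this by an integration by parts in the spirit of~\cite{MO}. We have not seen this choice of cutoff elsewhere.

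\subsection{Summary.}
Section~\ref{sec:conseq} derives Theorem~\ref{thm:class} and some corollaries from Theorem~\ref{thm:main}. In Section~\ref{sec:reform} we rewrite~\eqref{eq:pb} in terms of $h$ and introduce the osculating center. Section~\ref{sec:integral} contains the two integral identities, which are used in Section~\ref{sec:proof} to prove Theorem~\ref{thm:main}. Elementary facts about $\G$ are collected in the Appendix. The letter $C$ denotes constants depending only on $m$, $k$ and $p$.

\section{Consequences}\label{sec:conseq}

\subsection{Entire solutions.}

\begin{proof}[Proof of Theorem~\ref{thm:class} from Theorem~\ref{thm:main}]
Let $u$ be a solution on $\G$. The function $R\mapsto U(B_R)$ is nonnegative and nondecreasing, and it tends to zero as $R\to\infty$ by~\eqref{eq:decay}. Hence it vanishes identically. By Theorem~\ref{thm:main}-(ii), $p=p^*$ and $u$ agrees with a bubble on every ball. Since bubbles are real analytic, it is the same bubble on all of them.
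\end{proof}

Nonnegative weak solutions of the Yamabe equation with $\na u\in L^2$ and $u\in L^{2Q/(Q-2)}$ are bounded, see~\cite{GV1}. Theorem~\ref{thm:class} therefore contains the following statement.

\begin{corollary}[Garofalo--Vassilev conjecture, Iwasawa case]
On a group of Iwasawa type, every nontrivial nonnegative weak solution of~\eqref{eq:pb} with $p=p^*$, $\na u\in L^2(\G)$ and $u\in L^{2Q/(Q-2)}(\G)$ is a bubble.
\end{corollary}

\subsection{Local solutions.}
Theorem~\ref{thm:main}-(iii) also says that $P$ is almost constant, in an integral sense, for every solution on a large ball.

\begin{corollary}
If $u$ solves~\eqref{eq:pb} near $\overline{B_{2R}}$, then $\int_{B_R}u^2\,|\na\sqrt P|^2\leq C\,R^{-\beta}$.
\end{corollary}

\begin{proof}
We have $u^2=h^{1-Q/2}$. By~\eqref{eq:gradP} and~\eqref{eq:coerc} below, $|\na\sqrt P|^2\leq160\,\cD/h$. Now apply~\eqref{eq:UD} and~\eqref{eq:decay}.
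\end{proof}

In the subcritical range we obtain a universal pointwise bound. The rescaling argument is the usual one, compare~\cite{PQS}.

\begin{corollary}
Let $1<p<p^*$. If $u$ solves~\eqref{eq:pb} in $B_R$, then $u(0)\leq C\,R^{-2/(p-1)}$.
\end{corollary}

\begin{proof}
By scaling we may take $R=2$. Suppose that $u_j(0)\to\infty$ for a sequence of solutions. Let $q_j$ maximize $(1-|q|)^{2/(p-1)}u_j(q)$ on $\overline{B_1}$, and set $d_j=1-|q_j|$ and $\ep_j=u_j(q_j)^{-(p-1)/2}$. Then $d_j/\ep_j\geq u_j(0)^{(p-1)/2}\to\infty$.

The functions $v_j(g)=u_j(q_j\cdot\delta_{\ep_j}g)/u_j(q_j)$ solve~\eqref{eq:pb}, and $v_j(0)=1$. By~\eqref{eq:shift} they are bounded by $2^{2/(p-1)}$ for $|g|\leq d_j/(4\ep_j)$. By the interior estimates of~\cite{Fol}, a subsequence converges locally uniformly to a nonnegative weak solution $v$ on $\G$ with $v(0)=1$. This contradicts Theorem~\ref{thm:class}-(ii).
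\end{proof}

\section{An equivalent formulation of the problem}\label{sec:reform}

\subsection{The equation for $h$.}
Since $\Delta u=-\frac{Q-2}4\,h^{-(Q+2)/4}\big(\Delta h-(Q+2)\mu\big)$, equation~\eqref{eq:pb} is equivalent to
\begin{equation}\label{eq:pbh}
\Delta h\,=\,(Q+2)\,\mu+m\,h^\sigma\,=\,m\la+2(k+1)\,\mu\,.
\end{equation}
By~\eqref{eq:cliff}, the vectors $J_A\xi$ are orthogonal and have length $|\xi|$. So $\Pi$ is $2\mu$ times the orthogonal projection onto $V_\xi$, and~\eqref{eq:pbh} says precisely that $\tr S=0$. We abbreviate
\[
\psi=\sigma h^{\sigma-1}\,,\qquad \Gamma=\sum_\al J_\al G_\al\,,\qquad |G|^2=\sum_\al|G_\al|^2\,,
\]
and we note that $0\leq h\psi\leq\la$.

We have $J^2=-\tau I$ and $\ip{J_\al\xi}{J\xi}=t_\al|\xi|^2$. From these we get
\begin{equation}\label{eq:prod}
\ip y\xi=4\la\mu\,,\quad \ip y{J\xi}=-4\tau\mu\,,\quad \ip{J_\al y}\xi=4\mu t_\al\,,\quad h|y|^2=4\rho\mu\,,\quad (\la+J)y=P\xi\,.
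\end{equation}

By~\eqref{eq:Dxi},
\[
\tfrac12\na|\xi|^2=(H-J)\xi=hy+2\mu\xi+2he\,.
\]
This gives the first of the following formulas. The others follow from it and from the definitions:
\begin{equation}\label{eq:grad}
\na\mu=\tfrac12y+e\,,\qquad \na\la=\tfrac12y+e+\psi\xi\,,\qquad \na\tau=Jy+2G_t\,,\qquad \sum_\al J_\al\na t_\al=\Gamma-\tfrac k2\,y\,.
\end{equation}
Next, $\dv(J_\al\xi)=\tr(J_\al(H+J))=-m\,t_\al$. Combining this with~\eqref{eq:prod} and~\eqref{eq:grad}, we find
\begin{equation}\label{eq:aux}
\begin{gathered}
\dv(J\xi)=2k\la\mu-m\tau-\ip\Gamma\xi\,,\\
\ip{\na\la}{J\xi}=\ip{\na\mu}{J\xi}=\ip e{J\xi}-2\tau\mu\,,\qquad \ip{\na\tau}\xi=4\tau\mu+2\ip{G_t}\xi\,.
\end{gathered}
\end{equation}
Since $T_\al\xi=2\na t_\al$, we have $hT_\al\mu=\ip\xi{\na t_\al}-2\mu t_\al=\ip\xi{G_\al}$. Differentiating~\eqref{eq:pbh} now yields
\begin{equation}\label{eq:diffeq}
\na\Delta h=(Q+2)\na\mu+m\psi\xi\,,\qquad h\,\Delta t_\al=\tfrac{Q+2}2\,\ip{G_\al}\xi+mh\psi\,t_\al\,.
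\end{equation}

\begin{lemma}\label{le:alg}
Under Assumption~\ref{ass:J2},
\begin{equation}\label{eq:alg}
\frac1{2P}\sum_AJ_Ay\otimes J_Ay=\Pi\,,\qquad\quad \ip e{J\xi}+\sum_\al\ip{s_\al}{J_\al J\xi}=0\,.
\end{equation}
\end{lemma}

\begin{proof}
Both identities are trivial where $\xi=0$. Elsewhere, $y$ and $J\xi$ lie in $V_\xi$, and by Assumption~\ref{ass:J2} so do all the vectors $J_Ay$ and $J_AJ\xi$.

The $J_Ay$ thus form an orthogonal basis of $V_\xi$, made of vectors of squared length $4P\mu$. This proves the first identity.

For the second, expand $J_AJ\xi$ in the basis $(J_B\xi)$:
\[
\sum_A\ip{SJ_A\xi}{J_AJ\xi}\,=\,|\xi|^{-2}\sum_{A,B}\ip{J_AJ\xi}{J_B\xi}\,\ip{SJ_A\xi}{J_B\xi}\,.
\]
The second factor is symmetric in $A,B$. The first is antisymmetric, because $J_B^{\top}J_A+J_A^{\top}J_B=2\delta_{AB}I$ and $\ip{J\xi}\xi=0$. Hence the sum vanishes.
\end{proof}

\begin{remark}\label{rem:model}
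For the bubble $u_1$ we have $h=(1+|a|^2/4)^2+|b|^2$ and $\sigma=0$. One finds $t=b$, $\mu=|a|^2/4$, $\xi=(\la+J)a$, $P=1$, $y=a$, and
\[
H=\la I+\tfrac12\sum_AJ_Aa\otimes J_Aa\,.
\]
Thus $G_\al=0$, and $S=0$ by Lemma~\ref{le:alg}. In particular~\eqref{eq:pbh} holds. Dilations and left translations give the same conclusions for all bubbles, with $P=\ep^{-2}$.
\end{remark}

\subsection{The defect.}
The distance of $u$ from being a bubble will be measured by
\begin{equation}\label{eq:N}
\cN\,=\,\frac\la h\,|S|^2+|G|^2+\psi\la\mu\,.
\end{equation}
By the orthogonality of the vectors $J_A\xi$ and by $h\psi\leq\la$,
\begin{equation}\label{eq:es}
|e|^2+\sum_\al|s_\al|^2\,\leq\,\frac\mu h\,|S|^2\,\leq\,\cN\,,\qquad |\psi\xi|^2=4h\psi^2\mu\leq4\psi\la\mu\,.
\end{equation}
Writing $\hat e=e+\psi\xi$, we deduce that
\begin{equation}\label{eq:Zbound}
|\hat e|\leq3\sqrt{\cN}\,,\qquad |Z|\leq6\sqrt{\rho\,\cN}\,.
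\end{equation}
By~\eqref{eq:grad} and the last identity in~\eqref{eq:prod}, $\na\rho=P\xi+2(\la\hat e+G_t)$. Therefore
\begin{equation}\label{eq:gradP}
\na P=\frac2h\,(\la\hat e+G_t)\,,\qquad \frac{|\na P|}{P}\leq8\sqrt{\cN/\rho}\,.
\end{equation}

\subsection{The osculating center.}
Define
\begin{equation}\label{eq:xz}
x=\frac yP\in\R^m\,,\qquad z=\frac tP\in\R^k\,,\qquad c(q)=q\cdot\big(x(q),z(q)\big)^{-1}\,.
\end{equation}
These maps are smooth, because $\rho>0$. If $u$ is a bubble, $c$ is its center. By~\eqref{eq:prod},
\begin{equation}\label{eq:xzsize}
\xi=(\la+J)x\,,\qquad |x|^2=\frac{4h\mu}\rho\,,\qquad |z|\leq\frac h{\sqrt\rho}\,.
\end{equation}

\begin{lemma}\label{le:center}
For every $v\in\R^m$,
\begin{align}
\label{eq:Dx}(\la+J)(\na_vx-v)&=Sv-\ip{\hat e}v\,x-\sum_\al\ip{G_\al}v\,J_\al x\,,\\
\label{eq:Dz}\na_vz_\al-\tfrac12\ip{J_\al x}v&=\frac{\ip{G_\al}v}P-z_\al\,\frac{\na_vP}P\,.
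\end{align}
In particular, on the set $\{\la\geq h\}$ we have, for $|v|=1$,
\begin{equation}\label{eq:conc}
|x|\leq2\,,\qquad|z|\leq1\,,\qquad |\na_vx-v|+\big|\na_vz-\tfrac12[x,v]\big|\leq18\sqrt{\cN/\rho}\,.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating $\xi=(\la+J)x$ and using~\eqref{eq:Dxi} gives
\[
(H+J)v=(\la+J)\na_vx+\ip{\na\la}v\,x+\sum_\al\ip{\na t_\al}v\,J_\al x\,.
\]
Insert $\na\la=\frac12y+\hat e$ and $\na t_\al=\frac12J_\al y+G_\al$. The terms containing $y$ add up to $\Pi v$ by~\eqref{eq:alg}, and~\eqref{eq:Dx} follows. Formula~\eqref{eq:Dz} is the derivative of $z_\al=t_\al/P$.

On $\{\la\geq h\}$ we have $h\leq\la\leq\sqrt\rho$, $1/P\leq1/\sqrt\rho$ and $|S|\leq\sqrt\cN$. The bounds on $x$ and $z$ then follow from~\eqref{eq:xzsize}. Since $\la+J$ multiplies lengths by $\sqrt\rho$, the last bound follows from~\eqref{eq:Dx}, \eqref{eq:Dz}, \eqref{eq:Zbound} and~\eqref{eq:gradP}.
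\end{proof}

\section{Integral identities}\label{sec:integral}

\subsection{First integral identity.}
We begin with the divergences of the three fields that make up $Z$.

\begin{lemma}\label{le:div}
For every solution of~\eqref{eq:pbh},
\begin{align}
\label{eq:dive}h\dv e&=\tfrac12|S|^2+\ip S\Pi+\tfrac{Q-3}2\ip e\xi+\tfrac32\ip\Gamma\xi+2(m-1)h\psi\mu\,,\\
\label{eq:divG}h\dv G_t&=h|G|^2+\tfrac Q2\ip{G_t}\xi-\tfrac\la2\ip\Gamma\xi+\ip\Gamma{J\xi}-\tfrac12\ip e{J\xi}+mh\psi\tau\,,\\
\label{eq:divs}2h\dv s_t&=2h\sum_\al\ip{G_\al}{s_\al}+\la\ip S\Pi-\la\ip e\xi+(Q-2)\ip e{J\xi}+3\ip\Gamma{J\xi}\,.
\end{align}
\end{lemma}

\begin{proof}
We use~\eqref{eq:pbh}--\eqref{eq:diffeq} throughout.

\emph{Proof of~\eqref{eq:dive}.} Recall that $e=\na\mu-\frac12y$. From $hy=\la\xi-J\xi$ we obtain
\[
h\dv y=\la\Delta h+\ip{\na\la}\xi-\dv(J\xi)-\ip y\xi=m\rho+\ip{e+\Gamma}\xi+4h\psi\mu\,.
\]
From $h\mu=|\xi|^2/4$ and the Bochner formula~\eqref{eq:boch},
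\[
h\Delta\mu=\tfrac12|H|^2+\tfrac m2\tau+\tfrac{Q-2}2\ip{\na\mu}\xi+2mh\psi\mu+2\ip\Gamma\xi-4k\la\mu-\mu\Delta h\,.
\]
Here $\ip{\na\mu}\xi=2\la\mu+\ip e\xi$. Since $S$ is trace free,
\[
|H|^2=|S|^2+2\ip S\Pi+m\la^2+4(k+1)(\la\mu+\mu^2)\,.
\]
The terms in $\mu^2$ cancel, and the coefficient of $\la\mu$ is $2(k+1)+(Q-2)-4k-m=0$. Thus
\[
h\Delta\mu=\tfrac12|S|^2+\ip S\Pi+\tfrac m2\rho+\tfrac{Q-2}2\ip e\xi+2\ip\Gamma\xi+2mh\psi\mu\,.
\]
Subtracting $\frac12h\dv y$ gives~\eqref{eq:dive}.

\emph{Proof of~\eqref{eq:divG}.} We have $G_t=\frac12\na\tau-\frac12Jy$. From $hJy=\la J\xi+\tau\xi$ we obtain
\begin{align*}
h\dv(Jy)&=\ip{\na\la}{J\xi}+\la\dv(J\xi)+\ip{\na\tau}\xi+\tau\Delta h-4\tau\mu\\
&=2k\rho\mu+\ip e{J\xi}-\la\ip\Gamma\xi+2\ip{G_t}\xi\,.
\end{align*}
Moreover $\sum_\al|\na t_\al|^2=\frac k4|y|^2-\ip\Gamma y+|G|^2$. Since $\frac12\Delta\tau=\sum_\al(|\na t_\al|^2+t_\al\Delta t_\al)$, this gives
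\[
\tfrac12h\Delta\tau=k\rho\mu-\la\ip\Gamma\xi+\ip\Gamma{J\xi}+h|G|^2+\tfrac{Q+2}2\ip{G_t}\xi+mh\psi\tau\,.
\]
Subtracting $\frac12h\dv(Jy)$ gives~\eqref{eq:divG}.

\emph{Proof of~\eqref{eq:divs}.} Let $W=J\xi$. We compute the divergence of
\[
\na_W\xi=(H+J)J\xi=(\la+2\mu)J\xi-\tau\xi+2h\,s_t
\]
in two ways. The expression on the right, together with $\ip{s_t}\xi=\ip e{J\xi}$, gives
\begin{equation}\label{eq:way1}
\begin{aligned}
\dv(\na_W\xi)={}&2h\dv s_t+5\ip e{J\xi}-(\la+2\mu)\ip\Gamma\xi-2\ip{G_t}\xi\\
&+(\la+2\mu)(2k\la\mu-m\tau)-10\tau\mu-\tau\Delta h\,.
\end{aligned}
\end{equation}
On the other hand, $\na_vW=J(H+J)v+\sum_\al\ip{\na t_\al}vJ_\al\xi$ and $\tr(J(H+J)^2)=-2\tau\Delta h$. So~\eqref{eq:divW} gives
\begin{equation}\label{eq:way2}
\begin{aligned}
\dv(\na_W\xi)={}&-2\tau\Delta h+\sum_\al\ip{\na t_\al}{(H+J)J_\al\xi}\\
&+(Q+2)\big(\ip e{J\xi}-2\tau\mu\big)+2\ip\Gamma{J\xi}+4k\tau\mu\,.
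\end{aligned}
\end{equation}
Since $JJ_\al=-J_\al J-2t_\al I$, we have
\[
(H+J)J_\al\xi=hJ_\al y+2\mu J_\al\xi-2t_\al\xi+2h\,s_\al\,.
\]
By the second identity in~\eqref{eq:alg} and by $\ip S\Pi=\ip e\xi+\sum_\al\ip{s_\al}{J_\al\xi}$,
\[
h\sum_\al\ip{s_\al}{J_\al y}=\la\ip S\Pi-\la\ip e\xi+\ip e{J\xi}\,.
\]
The two parts of $\na t_\al=\frac12J_\al y+G_\al$ therefore contribute
\begin{align*}
\tfrac12\sum_\al\ip{J_\al y}{(H+J)J_\al\xi}&=2k\rho\mu+4k\la\mu^2-4\tau\mu+\la\ip S\Pi-\la\ip e\xi+\ip e{J\xi}\,,\\
\sum_\al\ip{G_\al}{(H+J)J_\al\xi}&=-(\la+2\mu)\ip\Gamma\xi+\ip\Gamma{J\xi}-2\ip{G_t}\xi+2h\sum_\al\ip{G_\al}{s_\al}\,.
\end{align*}
Insert these in~\eqref{eq:way2} and compare with~\eqref{eq:way1}. The result is~\eqref{eq:divs}, with the additional term $\tau\,(m\la+2(k+1)\mu-\Delta h)$ on the right. This term vanishes by~\eqref{eq:pbh}.
\end{proof}

\begin{proposition}\label{prop:id}
For every solution of~\eqref{eq:pbh} we have $\dv(h^{-Q/2}Z)=h^{-Q/2}\cD$, where
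\begin{equation}\label{eq:D}
\cD=\frac\la{2h}|S|^2+|e|^2+3|G|^2-2\sum_\al\ip{G_\al}{s_\al}+\psi\,\big[\ip e\xi+2(m-1)\la\mu+3m\tau\big]\,.
\end{equation}
Moreover,
\begin{equation}\label{eq:coerc}
\cD\,\geq\,\cN/10\,,
\end{equation}
and for every admissible $\Omega$
\begin{equation}\label{eq:UD}
U(\Omega)\,=\int_\Omega h^{-Q/2}\,\cD\,.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{eq:grad},
\[
h\dv(\la e)=\la h\dv e+h|e|^2+h\psi\ip e\xi+\tfrac\la2\ip e\xi-\tfrac12\ip e{J\xi}\,.
\]
Insert~\eqref{eq:dive}, subtract~\eqref{eq:divs} and add three times~\eqref{eq:divG}. The terms $\la\ip S\Pi$, $\la\ip\Gamma\xi$ and $\ip\Gamma{J\xi}$ cancel, and we are left with
\[
h\dv Z=h\,\cD+\tfrac Q2\big(\la\ip e\xi-2\ip e{J\xi}+3\ip{G_t}\xi\big)=h\,\cD+\tfrac Q2\ip Z\xi\,.
\]
This is the claimed identity, and~\eqref{eq:UD} follows from the Divergence Theorem.

To prove~\eqref{eq:coerc}, we use~\eqref{eq:es} to write
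\[
2\sum_\al\ip{G_\al}{s_\al}\leq\frac25\sum_\al|s_\al|^2+\frac52|G|^2\leq\frac{2\la}{5h}|S|^2+\frac52|G|^2\,,\qquad |e|^2+\psi\ip e\xi\geq-\frac{|\psi\xi|^2}4\geq-\psi\la\mu\,.
\]
Hence $\cD\geq\frac\la{10h}|S|^2+\frac12|G|^2+(2m-3)\psi\la\mu$, and $m\geq2$.
\end{proof}

\subsection{Second integral identity.}
On the set $\{\la\leq2h\}$ the horizontal gradient of $\log h$ is bounded, but its vertical derivatives need not be. We control them with the divergence of $J\xi/(\la+h)$.

\begin{proposition}\label{prop:vert}
Let $\chi$ be a smooth function, compactly supported in the domain of $u$, with $0\leq\chi\leq1$ and $|\na\chi|\leq1$. Then
\begin{equation}\label{eq:vert}
\int_{\{\la\leq2h\}}\chi^4\,h^{-Q/2}\rho\;\leq\;C\int_{{\rm supp}\,\chi}\big(1+h^{-Q/2}\cN\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{eq:pbh}, $\dv(\xi/h)\geq(Q-2)\mu/h\geq2\mu/h$. Multiply by $\chi^2$, integrate by parts and apply the Cauchy--Schwarz inequality. Since $|\xi|/h=2\sqrt{\mu/h}$, we get
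\begin{equation}\label{eq:log}
\int\chi^2\,\frac\mu h\,\leq\,4\int|\na\chi|^2\,.
\end{equation}

Set $\Lambda=\la+h$, $Y=J\xi/\Lambda$ and $\nu=h\sqrt\tau/\Lambda$. Since $\ip{J\xi}\xi=0$, formulas~\eqref{eq:aux} give
\[
\dv Y=-\frac{(m\Lambda-2\mu)\,\tau}{\Lambda^2}+\frac{2k\la\mu-\ip\Gamma\xi}\Lambda-\frac{\ip e{J\xi}}{\Lambda^2}\,.
\]
We have $m\Lambda-2\mu\geq2h$, $|\xi|=2\sqrt{h\mu}\leq\Lambda$ and $|\Gamma|\leq\sqrt k\,|G|$. Therefore
\[
-h\dv Y\geq2\nu^2-2kh\mu-\sqrt k\,h|G|-|e|\nu\,,\qquad h|Y|=2\nu\sqrt{h\mu}\,.
\]

On $\{\la\leq2h\}$ we have $h^\sigma\leq2h$, that is, $h\geq h_0:=2^{-1/(1-\sigma)}$. Choose a smooth function $\theta=\theta(h)$ with values in $[0,1]$, equal to $1$ for $h\geq h_0$ and to $0$ for $h\leq h_0/2$. The divergence of $\chi^4\theta h^{1-Q/2}Y$ has integral zero, and $Y$ is orthogonal to $\na h$. Hence
\[
2\int\chi^4\theta h^{-Q/2}\nu^2\leq\int\theta h^{-Q/2}\Big[\chi^4\big(2kh\mu+\sqrt k\,h|G|+|e|\nu\big)+8\chi^3\nu\sqrt{h\mu}\,\Big]\,.
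\]
By Young's inequality and~\eqref{eq:es}, this implies
\[
\int\chi^4\theta h^{-Q/2}\nu^2\leq C\int\chi^2\theta\,h^{-Q/2}\cN+C\int\chi^2\theta\,h^{2-Q/2}\Big(1+\frac\mu h\Big)\,.
\]
Since $Q\geq4$, we have $\theta h^{2-Q/2}\leq C$. By~\eqref{eq:log}, the last integral is thus at most $C$ times the measure of ${\rm supp}\,\chi$. To conclude, note that $\theta=1$ and $\rho\leq4h^2+9\nu^2$ on $\{\la\leq2h\}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Monotonicity.}
Statement (i) follows from~\eqref{eq:UD} and~\eqref{eq:coerc}.

\subsection{Rigidity.}
If $u$ is a bubble on $\Omega$, then $Z=0$ there by Remark~\ref{rem:model}, and $U(\Omega)=0$.

Conversely, let $U(\Omega)=0$. Then $\cN=0$ in $\Omega$. By~\eqref{eq:comm}, a function with $\na f=0$ on $\Omega$ also satisfies $T_\al f=0$, and so it is constant.

If $\sigma>0$, then $\cN=0$ forces $\mu=0$. Thus $h$ is constant, which contradicts~\eqref{eq:pbh}. Hence $\sigma=0$, that is, $p=p^*$.

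By~\eqref{eq:gradP}, $P$ is a positive constant, say $\ep^{-2}$. By~\eqref{eq:Dx} and~\eqref{eq:Dz}, $\na_vx=v$ and $\na_vz=\frac12[x,v]$. Lemma~\ref{le:chain} then shows that the center $c$ is a constant $q_0$, so that $(x,z)=q_0^{-1}q$. Finally, $\mu=P|x|^2/4$ and $t=Pz$, whence
\[
h=\frac{(1+\mu)^2+\tau}P=\frac{(\ep^2+|x|^2/4)^2+|z|^2}{\ep^2}\,.
\]
This means that $u(q)=u_\ep(q_0^{-1}q)$ on $\Omega$, and statement (ii) is proved.

\subsection{Decay.}
The main step is an inequality at a fixed scale.

\begin{proposition}\label{prop:step}
There are constants $L$ and $C$, depending only on $m$, $k$ and $p$, such that for every solution and every $R>0$ with $B_{R+L}$ admissible,
\begin{equation}\label{eq:step}
U(B_R)\,\leq\,\tfrac12\,U(B_{R+L})+C\,(R+L)^Q\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $L\geq16$. The constants below do not depend on $L$, which is fixed at the end.

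\emph{Step 1: truncation of the center.} Set $r=\la/h$. Let $\kappa=\kappa(r)$ be a fixed smooth function with values in $[0,1]$, equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$. Define
\[
\tilde x=\kappa x\,,\qquad\tilde z=\kappa z\,,\qquad\tilde c(q)=q\cdot(\tilde x,\tilde z)^{-1}\,.
\]
By~\eqref{eq:conc}, $|\tilde x|\leq2$ and $|\tilde z|\leq1$ everywhere. So~\eqref{eq:shift} gives
\begin{equation}\label{eq:near}
\big|\,|\tilde c(q)|-|q|\,\big|\leq4\leq L/4\,.
\end{equation}
For a unit vector $v$, consider the quantities of Lemma~\ref{le:chain},
\[
\mathsf A_v=v-\na_v\tilde x\,,\qquad \mathsf B_v=\tfrac12[\tilde x,v+\mathsf A_v]-\na_v\tilde z\,.
\]
We claim that
\begin{equation}\label{eq:AB}
|\mathsf A_v|+|\mathsf B_v|\,\leq\,C\Big(\sqrt{\cN/\rho}+\mathbf 1_{\{r\leq2\}}\Big)\,.
\end{equation}
On $\{r>2\}$ this follows from~\eqref{eq:conc}. On $\{r<1\}$ we have $\mathsf A_v=v$ and $\mathsf B_v=0$.

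On $\{1\leq r\leq2\}$, in view of~\eqref{eq:conc}, we only have to bound the terms produced by $\na\kappa$. There $\mu\leq2h$ and $h\leq\sqrt\rho$. By~\eqref{eq:prod} and~\eqref{eq:xzsize}, this gives
\[
|y|\leq C\sqrt\rho\,,\qquad|\xi|\leq Ch\,,\qquad|x|+|z|\leq C\,h/\sqrt\rho\,.
\]
Since $h\na r=\frac12y+\hat e-r\xi$, we obtain from~\eqref{eq:Zbound}
\[
(|x|+|z|)\,|\na r|\leq C\big(1+\sqrt{\cN/\rho}\,\big)\,,
\]
and~\eqref{eq:AB} follows.

\emph{Step 2: the cutoff function.} Let $\eta_0$ be a smooth function of the gauge with values in $[0,1]$. We take it equal to $1$ on $B_{R+L/4}$, equal to $0$ outside $B_{R+L/2}$, and with slope at most $8/L$. By~\eqref{eq:gauge}, $|\na\eta_0|+|T\eta_0|\leq C/L$.

Set $\eta=\eta_0\circ\tilde c$. By~\eqref{eq:near}, $\eta=1$ on $B_R$ and $\eta=0$ outside $B_{R+3L/4}$. By Lemma~\ref{le:chain} and~\eqref{eq:AB},
\[
|\na\eta|\leq\frac CL\Big(\sqrt{\cN/\rho}+\mathbf 1_{\{r\leq2\}}\Big)\,.
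\]

\emph{Step 3: absorption.} Proposition~\ref{prop:id} and the bound on $Z$ in~\eqref{eq:Zbound} give
\[
U(B_R)\leq\int\eta\,h^{-Q/2}\cD=-\int h^{-Q/2}\ip Z{\na\eta}\leq\frac CL\int_{B_{R+3L/4}}h^{-Q/2}\big(\cN+\rho\,\mathbf 1_{\{r\leq2\}}\big)\,.
\]
Apply Proposition~\ref{prop:vert} with a function $\chi$ of the gauge which equals $1$ on $B_{R+3L/4}$ and is supported in $B_{R+L}$. Such a function with $|\na\chi|\leq1$ exists because $L/4\geq4$. Using~\eqref{eq:coerc} and~\eqref{eq:UD}, we arrive at
\[
U(B_R)\leq\frac{C_1}L\Big(U(B_{R+L})+(R+L)^Q\Big)\,,
\]
with $C_1=C_1(m,k,p)$. Choosing $L=\max\{16,2C_1\}$ proves~\eqref{eq:step}.
\end{proof}

We now use scale invariance. Let $\gamma=2/(1-\sigma)$. If $h$ solves~\eqref{eq:pbh}, so does $h^{(s)}=s^{-\gamma}\,h\circ\delta_s$ for every $s>0$. Under this change the various quantities are composed with $\delta_s$ and multiplied by the following factors:
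\begin{itemize}
\item $\la$, $\mu$, $t_\al$ and $S$ by $s^{2-\gamma}$;
\item $e$, $s_\al$ and $G_\al$ by $s^{3-\gamma}$;
\item $\psi$ by $s^2$.
\end{itemize}
Hence $\cD$ is multiplied by $s^{6-2\gamma}$. By~\eqref{eq:UD}, the flux of $h^{(s)}$ satisfies
\[
U^{(s)}(B_R)=s^{\gamma Q/2+6-2\gamma-Q}\,U(B_{sR})=s^\beta\,U(B_{sR})\,.
\]
Applying~\eqref{eq:step} to $h^{(s)}$ with $s=d/L$, we find that
\[
U(B_{R'})\leq\tfrac12\,U(B_{R'+d})+C\,d^{-\beta-Q}\,(R'+d)^Q
\]
for all $R',d>0$ such that $B_{R'+d}$ is admissible.

The first term on the right is removed by a standard iteration, as in~\cite{GG}. Let $B_{2R}$ be admissible. Define $\omega\in(0,1)$ by $\omega^{\beta+Q}=2/3$, and set $R_j=(2-\omega^j)R$. Then $R_{j+1}-R_j=(1-\omega)\omega^jR$, so that
\[
U(B_{R_j})\leq\tfrac12\,U(B_{R_{j+1}})+C\,(3/2)^j\,R^{-\beta}\,.
\]
Iterating from $R_0=R$ and using statement (i), we get
\[
U(B_R)\leq2^{-N}U(B_{2R})+C\,R^{-\beta}\sum_{j<N}(3/4)^j\,.
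\]
Since $U(B_{2R})$ is finite, letting $N\to\infty$ proves~\eqref{eq:decay}. This completes the proof of Theorem~\ref{thm:main}. \qed

\appendix
\section{Technical results}

The facts below hold on every group of Heisenberg type.

\begin{lemma}
Let $h$ be a smooth function, and let $\xi$, $t_\al$, $J$, $\tau$ and $H$ be defined as in the Introduction. Let $W$ be a smooth $\R^m$-valued function, and write $\na W$ for the endomorphism $v\mapsto\na_vW$. Then
\begin{align}
\label{eq:Dxi}\na_v\xi&=(H+J)v\,,\\
\label{eq:boch}\tfrac12\Delta|\xi|^2&=|H|^2+m\tau+\Big\langle\xi\,,\na\Delta h+4\sum_\al J_\al\na t_\al\Big\rangle\,,\\
\label{eq:divW}\dv(\na_W\xi)&=\tr\big(\na W\circ(H+J)\big)+\Big\langle W,\na\Delta h+2\sum_\al J_\al\na t_\al\Big\rangle\,.
\end{align}
\end{lemma}

\begin{proof}
By~\eqref{eq:comm}, $X_iX_jh=H_{ij}+\ip{J\mathsf e_i}{\mathsf e_j}$, which is~\eqref{eq:Dxi}. Since the $T_\al$ are central,
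\[
\sum_iX_i[X_i,X_j]h=\sum_i[X_i,X_j]X_ih=2\sum_\al(J_\al\na t_\al)_j\,.
\]
It follows that
\[
\sum_iX_iX_jX_ih=X_j\Delta h+2\sum_\al(J_\al\na t_\al)_j\,,\qquad \Delta X_jh=X_j\Delta h+4\sum_\al(J_\al\na t_\al)_j\,.
\]
The first formula gives~\eqref{eq:divW}. The second gives~\eqref{eq:boch}, because $|H+J|^2=|H|^2+m\tau$.
\end{proof}

\begin{lemma}
Away from the origin the gauge satisfies
\begin{equation}\label{eq:gauge}
\big|\na|q|\big|\leq1\,,\qquad\big|T|q|\big|\leq2/|q|\,,
\end{equation}
where $T=(T_1,\dots,T_k)$. Moreover, for all $q$ and $g=(x,z)$ in $\G$,
\begin{equation}\label{eq:shift}
\big|\,|q\cdot g|-|q|\,\big|\,\leq\,|x|+2\sqrt{|z|}\,\leq\,2|g|\,.
\end{equation}
\end{lemma}

\begin{proof}
The vector $\na|q|^4=4|a|^2a+16\sum_\al b_\al J_\al a$ has length $4|a||q|^2$, and $T|q|^4=32\,b$. This gives~\eqref{eq:gauge}.

Now write $g=(x,0)\cdot(0,z)$. Right multiplication by $(x,0)$ is the time one flow of $\na_x$, so it changes the gauge by at most $|x|$. Right multiplication by $(0,z)$ changes the square of the gauge by at most $4|z|$, and hence the gauge by at most $2\sqrt{|z|}$.
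\end{proof}

\begin{lemma}\label{le:chain}
Let $(x,z)$ be any smooth map from an open subset of $\G$ to $\G$, and let $c(q)=q\cdot(x(q),z(q))^{-1}$. For every smooth function $f$ on $\G$ and every $v\in\R^m$,
\[
\na_v(f\circ c)=\ip{(\na f)\circ c}{\mathsf A_v}+\ip{(Tf)\circ c}{\mathsf B_v}\,,
\]
where $\mathsf A_v=v-\na_vx$ and $\mathsf B_v=\frac12[x,v+\mathsf A_v]-\na_vz$.
\end{lemma}

\begin{proof}
In coordinates, $c=(c_1,c_2)=(a-x,\,b-z-\frac12[a,x])$. Since $\na_va=v$ and $\na_vb=\frac12[a,v]$, we have
\[
\na_vc_1=\mathsf A_v\,,\qquad\na_vc_2=\tfrac12[a,\mathsf A_v]+\tfrac12[x,v]-\na_vz\,.
\]
In the frame $(X_i,T_\al)$ at the point $c$, this tangent vector has components $\mathsf A_v$ and $\na_vc_2-\frac12[c_1,\mathsf A_v]=\mathsf B_v$.
\end{proof}

\end{document}
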